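\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\SI}{SumIndex}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Truly Sublinear Approximate Distance Labeling\\ below $n^{3/2}$ Edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A distance labeling scheme stores a string at each vertex of a graph, and answers a distance query by looking at the two strings of the queried vertices. Kopelowitz, Korin, and Roditty [arXiv 2026] recently gave evidence that constant stretch does not permit short labels. Assuming that the Sum-Index problem needs $n^{1-o(1)}$ bits of communication, they showed that stretch below $1+1/k$ on graphs with $O(n^{1+1/k})$ edges needs labels of $n^{1-o(1)}$ bits.

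We prove, unconditionally, that the opposite holds for every $k\ge3$. For every constant $\gamma>0$ and every $0<\eps\le1$, undirected graphs with $O(n^{3/2-\gamma})$ edges and polynomially bounded weights have labels of stretch $1+\eps$ and size
\[
\tilde O\bigl(\eps^{-1}n^{1-\Omega_\gamma(1/\log^2(2/\eps))}\bigr).
\]
Thus truly sublinear labels exist for every constant stretch above $1$, in a range of densities that does not shrink with the stretch. For graphs with $O(n)$ edges, the saving in the exponent improves from $\Theta(\eps)$, which is optimal for hub labelings, to $\Omega(1/\log^2(2/\eps))$. The scheme is derived from labels for exact bounded-hop distances in directed graphs. We also close the polynomial gap for $2$-hop shortcut sets that was left open in the same work.
\end{abstract}

\section{Introduction}

A labeling scheme is a data structure that has been cut into pieces, one for each vertex, so that a query about two vertices touches only their two pieces~\cite{GPPR04}. A graph with few edges has a short description. It is natural to ask whether the distances in such a graph can also be cut into pieces that are much shorter than the rows of the distance matrix.

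\paragraph{Distance labeling schemes.}
An encoder sees a graph $G$ with $n$ vertices and $m$ edges, and gives each vertex a binary label. A decoder sees the labels of $u$ and $v$, but not $G$, and returns an estimate $\hat d(u,v)$. The scheme has \emph{stretch} $t$ if $\dist(u,v)\le\hat d(u,v)\le t\cdot\dist(u,v)$ for all pairs. Its \emph{size} is the length of the longest label. We call the size \emph{truly sublinear} if it is $O(n^{1-\delta})$ for a constant $\delta>0$.

\paragraph{Schemes for general graphs.}
For unweighted graphs, exact distances need and admit labels of $\Theta(n)$ bits~\cite{GPPR04,AGHP16}. With stretch $3$, labels of $\tilde O(\sqrt n)$ bits suffice~\cite{TZ05}. Any smaller stretch reveals adjacency in bipartite graphs, so it needs $\Omega(\sqrt m)$ bits by counting. Truly sublinear labels of small stretch are therefore possible only when $m$ is polynomially smaller than $n^2$.

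\paragraph{Schemes for sparse graphs.}
When $m=O(n)$, exact labels that save a roughly logarithmic factor were given in~\cite{ADKP16,GKU16}. For stretch $1+\eps$, the balls and landmarks used in the distance oracles of~\cite{PR13,AG13,Aga14} give labels of size $n^{1-\Theta(\eps)}$. To our knowledge this was the best bound. The same method applies to $m=n^{1+\alpha}$, but it saves a polynomial factor only when $\alpha=O(\eps)$.

All of these schemes for sparse graphs are based on \emph{hub labelings}~\cite{CHKZ03}. In a hub labeling, a vertex stores its distances to a set of hubs, and the decoder returns the length of the best route through a common hub. The limits of this method are known. Kosowski, Uzna\'nski, and Viennot~\cite{KUV19} showed that exact hub labelings of sparse graphs need $n^{1-o(1)}$ hubs per vertex. Kopelowitz, Korin, and Roditty~\cite{KKR26} showed that stretch $1+\eps$ needs $n^{1-O(\eps)}$ hubs per vertex when $m=O(n)$. They also showed that stretch below $1+1/k$ needs $n^{1-o(1)}$ hubs per vertex when $m=O(n^{1+1/k})$.

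\paragraph{Sum-Index.}
Both papers use a communication problem to argue that general labels do no better. In Sum-Index, two players know a string $S\in\{0,1\}^n$. One holds $i$ and the other holds $j$, and each sends one message to a referee, who must output $S[(i+j)\bmod n]$. Write $\SI(n)$ for the length of the longer message in an optimal protocol. The published upper bounds save only subpolynomial factors~\cite{PRS97,Amb96}.

The main theorem of~\cite{KKR26} concerns unweighted graphs with $O(n^{1+1/k})$ edges, for a constant $k$. It states that, for infinitely many $n$, stretch below $1+1/k$ needs labels of $\SI(n)/2^{O_k(\sqrt{\log n})}$ bits. Under the conjecture $\SI(n)=n^{1-o(1)}$, no truly sublinear scheme exists for these parameters.

\subsection{Our Results}

The question behind~\cite{KKR26} is whether a constant stretch close to $1$ allows truly sublinear labels at a fixed polynomial density. We show that it does, at every density polynomially below $n^{3/2}$. Throughout, edge weights are nonnegative integers bounded by a fixed polynomial in $n$.

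\begin{theorem}\label{thm:main}
For every constant $\gamma>0$ there is a constant $c>0$ with the following property. For every $0<\eps\le1$, weighted undirected graphs with $m=O(n^{3/2-\gamma})$ edges have a distance labeling scheme with stretch $1+\eps$ and size
\[
\tilde O\bigl(\eps^{-1}\,n^{1-c/\log^2(2/\eps)}\bigr).
\]
\end{theorem}

Taking $\gamma=1/6$ and $\eps=1/(2k)$ gives the parameters studied in~\cite{KKR26}.

\begin{corollary}\label{cor:k}
For every constant integer $k\ge3$, undirected graphs with $O(n^{1+1/k})$ edges have a distance labeling scheme with stretch strictly smaller than $1+1/k$ and size $n^{1-\Omega(1/\log^2k)}$.
\end{corollary}

The reduction of~\cite{KKR26} is not contradicted. Combined with Corollary~\ref{cor:k}, it shows that the conjecture $\SI(n)=n^{1-o(1)}$ is false. A good protocol for Sum-Index would not by itself give Corollary~\ref{cor:k}. The graphs in the reduction are subgraphs of one fixed graph that the referee knows, whereas our decoder knows nothing about the graph.

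Theorem~\ref{thm:main} is new for $m=O(n)$ as well. There the saving in the exponent, $c/\log^2(2/\eps)$, is exponentially larger for small $\eps$ than the $\Theta(\eps)$ that hub labelings can achieve.

Our main technical result concerns exact distances, and it holds in directed graphs. Let $\dist^h(u,v)$ be the minimum weight of a walk from $u$ to $v$ with at most $h$ edges.

\begin{theorem}\label{thm:hop}
For every constant $\gamma>0$ there is a constant $c>0$ with the following property. For every integer $h\ge1$, weighted directed graphs with $m=O(n^{3/2-\gamma})$ edges have a labeling scheme that returns $\dist^h(u,v)$ exactly and has size
\[
\tilde O\bigl(h\,n^{1-c/\log^2(2h)}\bigr).
\]
\end{theorem}

Labels for hop-constrained distances were studied by Filtser~\cite{Fil21}, who allows approximation in both the length and the number of hops. Theorem~\ref{thm:hop} allows neither. It also gives truly sublinear \emph{exact} distance labels for all bounded-degree graphs of logarithmic diameter, and in particular for all bounded-degree expanders (Corollary~\ref{cor:log}).

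\paragraph{Consequences for 2-hop structures.}
Section~\ref{sec:hubs} compares our labels with hub labelings. We show that for $m=O(n^{1+\alpha})$ and $0\le\alpha\le1/k$, a hub labeling of stretch below $1+1/k$ needs $n^{2-1/k+\alpha-o(1)}$ hubs in total. The same bound holds for shortcut sets that reduce the diameter from $2k$ to $2$. This matches the upper bound for shortcut sets in~\cite{KKR26}, and removes the polynomial gap left open there.

\subsection{Technical overview}

\paragraph{The proof template.}
Fix the source $u$, and regard the vertices as processors. Each processor has a \emph{table} that depends on the graph but not on $u$. All processors see an \emph{advice} string that depends on $u$ and is shorter than $n$ by a polynomial factor. We design a protocol in which the processors exchange few messages for few rounds, after which each $v$ knows its distance from $u$. The label of $u$ contains the advice. The label of $v$ contains the tables of a small set of processors, and the decoder simulates these processors.

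\paragraph{Recovering messages from outside.}
The simulated processors receive messages from processors that are not simulated, and listing all messages in the label of $u$ is too expensive. We place the processors at random points of a Boolean cube, and let the decoder simulate a Hamming ball around $v$. The label of $u$ holds a linear sketch of the messages that is polynomially shorter than their list. From this sketch, and from the messages sent \emph{by} a ball, the decoder recovers the messages sent \emph{to} a slightly smaller ball. One sketch serves all balls. Over $R$ rounds the radius can shrink by a $\Theta(1/R)$ fraction of the dimension per round, which gives a saving of $n^{\Omega(1/R^2)}$.

The sketch is the decomposition by which Dvir and Edelman~\cite{DE19} proved that matrices $f(x+y)$ over $\F_2$ are not rigid. It rests on the lemma of Croot, Lev, and Pach~\cite{CLP17}, and follows the work of Alman and Williams~\cite{AW17}. A similar splitting of monomials underlies the protocol of Babai, G\'al, Kimmel, and Lokam~\cite{BGKL03} for the analogue of Sum-Index over $\mathbb Z_2^t$. Serving many receivers with one short broadcast, each using its own side information, is the idea of~\cite{PRS97} and of coded caching and coded computing~\cite{MN14,STD17,LMYA18}. Messages are routed one block of coordinates at a time, as in~\cite{VB81}.

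\paragraph{Pruning.}
A Bellman--Ford step sends one message per edge, which is more than the simulation can afford. We put the current distances of a sample of the vertices in the advice. This gives each vertex an upper bound on its next distance, and only a few of its incoming edges improve on that bound. This is the usual sampling argument~\cite{CS89,KKT95}.

The useful point is that a vertex can find a short list containing all its improving outgoing edges \emph{without knowing its own distance}. Its distance determines how many of these edges are improving, but not the order in which they become improving. Hence all $h$ steps can be pruned at once. We then compose adjacent pruned steps and prune again, which takes $O(\log h)$ rounds in total.

\paragraph{The density bound.}
In the first pruning step, a vertex needs the upper bounds of all its out-neighbors. Its table therefore lists their incoming edges, which takes about $\Delta^2$ words in a graph of degree $\Delta$. The simulation needs tables polynomially shorter than $n$. This is the source of the exponent $3/2$.

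\section{Preliminaries}

Logarithms are to base $2$. The vertex set is $V=\{1,\dots,n\}$, and a \emph{word} has $O(\log n)$ bits. The notation $\tilde O$ hides factors polylogarithmic in $n$. Hidden constants may depend on $\gamma$ and on the polynomial that bounds the weights, but not on $h$ or $\eps$. The minimum of an empty set is $\infty$, and the minimum of two vectors is taken coordinatewise.

\paragraph{Hitting sets.}
Given at most $n$ subsets of $V$, each of size at least $\sigma$, there is a set of $O(n\log n/\sigma)$ vertices that meets all of them. Such a set can be found greedily.

\paragraph{The Boolean cube.}
We write $|w|$ for the Hamming weight of a binary vector $w$. We use two standard estimates:
\begin{equation}\label{eq:binom}
\sum_{i\le(\kappa-\rho)/2}\binom{\kappa}{i}\le2^\kappa e^{-\rho^2/(2\kappa)}\quad(\rho\ge0),
\qquad
\sum_{i\le\beta K}\binom Ki\le2^{\mathrm H(\beta)K}\quad(0<\beta\le\tfrac12),
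\end{equation}
where $\mathrm H$ is the binary entropy function.

The next lemma is the argument of~\cite{DE19}, applied to a shift. We include the proof because we need to know where the sparse part is supported.

\begin{lemma}\label{lem:shift}
Let $0\le\rho<\kappa$ be integers and let $t\in\F_2^\kappa$. There is a linear map $\Phi_t$, from functions $g:\F_2^\kappa\to\F_2$ to strings of at most $2^{\kappa+1}e^{-\rho^2/(2\kappa)}$ bits, with the following property. For every $g$ and every $b\in\F_2^\kappa$, the value $g(b+t)$ is determined by $b$, by $\Phi_t(g)$, and by the values $g(a)$ with $|a+b|\le\rho$.
\end{lemma}

\begin{proof}
Let $\delta_t$ be the indicator function of $t$. The polynomial $\prod_{i\in I}(1+w_i)$ equals $1$ at $w$ exactly when $I$ is contained in the zero set of $w$. The points with $|w|>\rho$ are those whose zero set has fewer than $\kappa-\rho$ elements. The inclusion matrix on sets with fewer than $\kappa-\rho$ elements is unitriangular. Hence some polynomial $P$ of degree less than $\kappa-\rho$ agrees with $\delta_t$ at every $w$ with $|w|>\rho$. Therefore
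\[
g(b+t)=\sum_a\delta_t(a+b)\,g(a)=\sum_aP(a+b)\,g(a)+\sum_{a:\,|a+b|\le\rho}(\delta_t+P)(a+b)\,g(a).
\]
Every monomial of $P(a+b)$ has degree at most $(\kappa-\rho)/2$ in $a$ or in $b$. Group the monomials by such a low-degree part. This writes the matrix $(P(a+b))_{b,a}$ as a sum of at most $2\sum_{i\le(\kappa-\rho)/2}\binom\kappa i$ matrices of rank at most one. By~\eqref{eq:binom}, it factors as $U\Phi_t$, where $\Phi_t$ has at most $2^{\kappa+1}e^{-\rho^2/(2\kappa)}$ rows. The first sum on the right is entry $b$ of $U\Phi_t(g)$, and the second uses only the stated values of $g$.
\end{proof}

If the values of $g$ are strings of a common length, we apply $\Phi_t$ to each bit position separately.

\section{Labels from Protocols with Advice}

\begin{definition}
In a \emph{protocol with advice}, each vertex $z$ starts with its identifier, a table $T_z$, and an advice string shared by all vertices. In each round, it sends messages of $O(1)$ words to vertices of its choice. Its messages and its final output are given by fixed deterministic rules, applied to its initial data and to the messages it has received.

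The protocol \emph{computes} a function $F$ on $V\times V$, with tables $(T_z)_{z\in V}$ and advice strings $(A_u)_{u\in V}$, if every vertex $v$ outputs $F(u,v)$ in the execution with advice $A_u$. The \emph{load} is the largest number of messages that one vertex sends or receives in one round of these $n$ executions.
\end{definition}

The decoder below knows the rules of the protocol. It is not given the tables, the advice strings, or $F$, except through the two labels.

\begin{theorem}\label{thm:sim}
For every constant $0<\gamma<1$ there is a constant $c>0$ with the following property. Suppose that a protocol with $1\le R=O(\log n)$ rounds computes $F$ with tables of at most $M$ bits, advice strings of at most $A$ bits, and load at most $D$, where $1\le D\le n^{O(1)}$. Then $F(u,v)$ can be decoded from labels of $u$ and $v$ of size
\[
A+\tilde O\bigl(n^\gamma M+D\,n^{1-c/R^2}\bigr).
\]
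\end{theorem}

\begin{proof}
Choose a constant $0<\beta<1/2$ with $\mathrm H(\beta)\le\gamma/2$, and set
\[
q=\lceil2/\gamma\rceil,\qquad\kappa=\Bigl\lceil\frac{\log n}{q+1}\Bigr\rceil,\qquad K=q\kappa,\qquad\rho=\lfloor\beta\kappa/R\rfloor.
\]
Then $n\le2^{K+\kappa}=O(n)$ and $2^\kappa=O(n^{\gamma/2})$. We view a \emph{point} of $\F_2^K$ as $q$ blocks of $\kappa$ bits. We ignore messages that a vertex sends to itself, and we write the sender and the recipient into every other message.

\paragraph{Placing the vertices.}
Let $\lambda=\lceil C\log n\rceil$ for a sufficiently large constant $C$. Choose $\psi:V\to\F_2^K$ from a $2\lambda$-wise independent family with uniform marginals. For example, evaluate a random polynomial of degree less than $2\lambda$ over the field with $2^{K+\kappa}$ elements, and keep $K$ bits. The description of $\psi$ has $O(\log^2n)$ bits.

A message from $z$ to $z'$ travels from $\psi(z)$ to $\psi(z')$ in $q$ steps. After step $i$, where $0\le i\le q$, it is at the point
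\[
\bigl(\psi(z')_1,\dots,\psi(z')_i,\ \psi(z)_{i+1},\dots,\psi(z)_q\bigr).
\]
Its \emph{cell} in step $i\ge1$ is the pair $(b,t)$, where $b$ is its point before the step and $t\in\F_2^\kappa$ is the change in block $i$. Specifying the cell is the same as specifying blocks $1,\dots,i$ of $\psi(z')$ and blocks $i,\dots,q$ of $\psi(z)$. Thus the cell is uniform over $2^{K+\kappa}\ge n$ possibilities.

We claim that $\psi$ can be chosen so that:
\begin{enumerate}
\item[(a)] every point is the image of at most $\lambda2^\kappa$ vertices;
\item[(b)] in every step of every round of each of the $n$ executions, every cell contains at most $4\lambda D$ messages.
\end{enumerate}
For (a), split $V$ into $2^\kappa$ groups of at most $2^K$ vertices. A given point receives $\lambda$ or more vertices of a given group with probability at most $\binom{2^K}{\lambda}2^{-K\lambda}\le1/\lambda!$.

For (b), note that the executions do not depend on $\psi$. The messages of one round form a loopless multigraph of maximum degree at most $2D$. Greedy edge coloring splits it into at most $4D$ matchings. Any $\lambda$ messages of one matching have $2\lambda$ distinct endpoints, so their cells are independent. Hence a given cell receives $\lambda$ or more messages of a given matching with probability at most $\binom n\lambda n^{-\lambda}\le1/\lambda!$.

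There are $n^{O(1)}$ events in total. By a union bound, (a) and (b) hold together with probability at least $1/2$. Fix such a $\psi$.

\paragraph{The labels.}
Fix an execution, a round, and a step $i$. Let the \emph{packet} $Q(b,t)$ be the sorted list of the messages in cell $(b,t)$. By (b), all packets can be padded to a common length $\ell=\tilde O(D)$. For each $t\in\F_2^\kappa$ and each assignment $y$ to the blocks other than $i$, define
\[
g_{t,y}(a)=Q\bigl((y,a),t\bigr)\qquad(a\in\F_2^\kappa),
\]
where $(y,a)$ is the point with $a$ in block $i$ and $y$ elsewhere. The \emph{sketch} of this step consists of all the strings $\Phi_t(g_{t,y})$ of Lemma~\ref{lem:shift}.

The label of a vertex $v$ contains:
\begin{itemize}
\item its identifier, the numerical parameters, and $\psi$;
\item the advice $A_v$, and the sketches of all $Rq$ steps of the execution with advice $A_v$;
\item the table of every vertex $z$ with $|\psi(z)+\psi(v)|\le Rq\rho$.
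\end{itemize}

\paragraph{Decoding.}
Given the labels of $u$ and $v$, consider the execution with advice $A_u$. Let $B(r)$ be the Hamming ball of radius $r$ around $\psi(v)$.

Let $r\ge\rho$, and suppose that the decoder knows all messages located at points of $B(r)$ before step $i$ of some round. Each message names its recipient, so the decoder knows $Q(b,t)$ for every $b\in B(r)$ and every $t$. Let $b'=(y,a')$ be a point of $B(r-\rho)$. The messages at $b'$ after the step are those in the packets $g_{t,y}(a'+t)$, for $t\in\F_2^\kappa$. By Lemma~\ref{lem:shift}, each of these packets is determined by the sketch and by the packets $g_{t,y}(a)$ with $|a+a'|\le\rho$. The latter are known, since $(y,a)\in B(r)$. Thus the decoder knows all messages located at points of $B(r-\rho)$ after the step.

We show by induction on $j$ that the decoder knows the state, after $j$ rounds, of every vertex placed in $B((R-j)q\rho)$. For $j=0$, this follows from the advice in the label of $u$ and the tables in the label of $v$. Given the claim for $j<R$, the decoder computes the messages that these vertices send in round $j+1$. Applying the previous paragraph $q$ times, it obtains all messages delivered to the vertices placed in $B((R-j-1)q\rho)$. This proves the claim for $j+1$. For $j=R$, the decoder knows the final state of $v$, and hence $F(u,v)$.

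\paragraph{Label size.}
Since $Rq\rho\le\beta K$, the ball $B(Rq\rho)$ has $O(n^{\gamma/2})$ points by~\eqref{eq:binom}. By (a), a label contains $\tilde O(n^\gamma)$ tables. The sketches have total length at most
\[
Rq\cdot2^\kappa\cdot2^{K-\kappa}\cdot2^{\kappa+1}e^{-\rho^2/(2\kappa)}\cdot\ell=\tilde O\bigl(Dn\,e^{-\rho^2/(2\kappa)}\bigr).
\]
For $x\ge0$ we have $\lfloor x\rfloor^2\ge x^2-2x$. With $x=\beta\kappa/R$, this gives $\rho^2/(2\kappa)\ge\beta^2\kappa/(2R^2)-1$. Hence $e^{-\rho^2/(2\kappa)}=O(n^{-c/R^2})$ for $c=\beta^2/(2q+2)$.
\end{proof}

\section{Exact Bounded-Hop Distances}

In this section we design a protocol with advice for $\dist^h$, and prove Theorem~\ref{thm:hop}.

A \emph{link} is a triple $(z,z',w)$ with tail $z\in V$, head $z'\in V$, and nonnegative integer weight $w$. A \emph{link set} contains at most one link for each ordered pair of vertices. Its \emph{degree} is the largest number of links that leave one vertex or enter one vertex. A link set $C$ acts on vectors indexed by $V$ by
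\[
(Cx)(z')=\min\{x(z)+w:(z,z',w)\in C\}.
\]

\subsection{Pruning a Link Set}

Fix an integer $\sigma\ge1$, a link set $C$, and a vector $x$ with finite entries. The following procedure uses two sets $S,S'\subseteq V$, the values of $x$ on $S$, and the values of $Cx$ on $S'$. It does not read any other entry of $x$.

\begin{enumerate}
\item For each vertex $z'$, compute the \emph{threshold}
\[
\theta(z')=\min\{x(z)+w:(z,z',w)\in C,\ z\in S\}.
\]
\item Each vertex $z$ \emph{selects} the $\sigma^2$ outgoing links $(z,z',w)$ with the largest values of $\theta(z')-w$, or all its outgoing links if it has fewer. Ties are broken by the identifier of the head.
\item Let $C^*$ consist of the selected links whose heads are not in $S'$. Let $\theta^*(z')=(Cx)(z')$ for $z'\in S'$, and let $\theta^*(z')=\theta(z')$ otherwise.
\end{enumerate}

\begin{lemma}\label{lem:prune}
For every $C$, $x$, and $\sigma$, there are sets $S,S'$ of size $O(n\log n/\sigma)$ such that $C^*$ has degree at most $\sigma^3$ and
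\[
Cx=\min(\theta^*,C^*x).
\]
\end{lemma}

\begin{proof}
For a given $S$, call a link $(z,z',w)$ \emph{improving} if $x(z)+w<\theta(z')$. Enlarging $S$ can only lower the thresholds, so it creates no improving links. A link whose tail is in $S$ is never improving.

For each vertex with at least $\sigma$ incoming links, take the tails of $\sigma$ incoming links with the smallest values of $x(z)+w$. Let $S_0$ be a hitting set for these sets of tails. With respect to $S_0$, every vertex has fewer than $\sigma$ improving incoming links. Hence at most $n/\sigma$ vertices have more than $\sigma^2$ improving outgoing links. Let $S$ consist of $S_0$ and these vertices. With respect to $S$, every vertex has at most $\sigma^2$ improving outgoing links.

A link $(z,z',w)$ is improving exactly when $\theta(z')-w>x(z)$. So, among the links leaving $z$, the improving ones have strictly larger values of $\theta(z')-w$ than all the others. Therefore every improving link is selected.

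At most $n\sigma^2$ links are selected. Let $S'$ be the set of vertices that are heads of more than $\sigma^3$ selected links. Then $|S'|\le n/\sigma$, and $C^*$ has degree at most $\sigma^3$.

Finally, both $\theta^*$ and $C^*x$ are coordinatewise at least $Cx$. Suppose that $\theta^*(z')>(Cx)(z')$. Then $z'\notin S'$, and a link attaining $(Cx)(z')$ is improving. This link belongs to $C^*$, so $(C^*x)(z')=(Cx)(z')$.
\end{proof}

\subsection{Composing Pruned Link Sets}

\begin{lemma}\label{lem:protocol}
Let $1\le h,\sigma\le n$ be integers. For weighted directed graphs with in-degrees and out-degrees at most $\Delta$, where $\Delta\ge1$, there is a protocol with advice that computes $\dist^h$ in $1+3\lceil\log h\rceil$ rounds. Its tables have $\tilde O(\Delta^2)$ bits, its advice strings have $\tilde O(hn/\sigma)$ bits, and its load is $O(h\sigma^6)$.
\end{lemma}

\begin{proof}
Let $W$ bound the edge weights, and let $h'=2^{\lceil\log h\rceil}$. Let $E$ be the link set consisting of the edges of the graph and a loop of weight $0$ at every vertex. Among parallel links we keep the lightest. Put $E_j=E$ for $1\le j\le h$, and let $E_j$ consist of the loops alone for $h<j\le h'$.

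The table of $z$ lists the links of $E$ that leave $z$. For each head $z'$ of such a link, it also lists all links of $E$ that enter $z'$. Because of the loop, this includes the links that enter $z$. The table has $O(\Delta^2)$ words.

Fix a source $u$, and let $\Lambda=hW+1$. Define
\[
x_0(u)=0,\qquad x_0(z)=\Lambda\quad(z\ne u),\qquad x_j=E_jx_{j-1}\quad(1\le j\le h').
\]
All entries of these vectors lie between $0$ and $\Lambda$. If $\dist^h(u,v)$ is finite, then it is less than $\Lambda$ and equals $x_{h'}(v)$. Otherwise $x_{h'}(v)=\Lambda$. So it suffices for each $v$ to learn $x_{h'}(v)$.

A \emph{summary} of an interval $[i,j]$ is a pair $(f,C)$, where $f$ is a vector whose entries may be infinite, $C$ is a link set of degree at most $\sigma^3$, and
\[
x_j=\min(f,Cx_i).
\]
The summary is \emph{known} if every vertex $z$ knows $f(z)$ and all links of $C$ that leave or enter $z$. We compute summaries of the dyadic subintervals of $[0,h']$ in order of length. All intervals of the same length are handled in parallel, and each message is tagged with its interval.

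Each interval uses the pruning procedure once. The advice contains $u$ and the parameters $h,\sigma,W$. For each interval, it also contains the sets $S,S'$ supplied by Lemma~\ref{lem:prune} and the required values on these sets. There are fewer than $4h$ intervals, so the advice has $O(hn\log n/\sigma)$ words.

\paragraph{Intervals of length one.}
For $[j-1,j]$, prune $E_j$ with respect to $x_{j-1}$. From its table and the advice, each vertex $z$ computes its own threshold and the thresholds of all its out-neighbors. It then selects its links, discards those whose heads are in $S'$, and sends each remaining link to its head. This takes one round, in which each vertex sends and receives at most $\sigma^3$ messages. By Lemma~\ref{lem:prune}, the pair $(\theta^*,E_j^*)$ is a summary, and it is known.

\paragraph{Merging two intervals.}
Let $(f_1,C_1)$ and $(f_2,C_2)$ be known summaries of $[i,l]$ and $[l,j]$. For each pair of links $(z,y,w_1)\in C_1$ and $(y,z',w_2)\in C_2$, form the link $(z,z',w_1+w_2)$. Let $C$ consist of the lightest such link for each ordered pair $(z,z')$. Then $C$ has degree at most $\sigma^6$, and
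\begin{equation}\label{eq:merge}
x_j=\min\bigl(f_2,\,C_2\min(f_1,C_1x_i)\bigr)=\min\bigl(f_2,\,C_2f_1,\,Cx_i\bigr).
\end{equation}
We prune $C$ with respect to $x_i$ in three rounds.
\begin{enumerate}
\item Each vertex $y$ forms all links $(z,z',w_1+w_2)$ that pass through it, and sends each one to both $z$ and $z'$. For each $(y,z',w_2)\in C_2$, it also sends $f_1(y)+w_2$ to $z'$. Now each vertex knows its incident links in $C$ and its entry of $C_2f_1$.
\item Each vertex $z'$ computes $\theta(z')$ from its incoming links and the advice. It sends this value to the tails of those links.
\item Each vertex selects its outgoing links, discards those whose heads are in $S'$, and sends each remaining link to its head.
\end{enumerate}
In each round, every vertex sends and receives $O(\sigma^6)$ messages for this interval. By~\eqref{eq:merge} and Lemma~\ref{lem:prune}, the pair $\bigl(\min(f_2,C_2f_1,\theta^*),\,C^*\bigr)$ is a summary of $[i,j]$, and it is known.

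\paragraph{The output.}
After $1+3\log h'$ rounds, a summary $(f,C)$ of $[0,h']$ is known. The advice contains $u$, so every vertex knows the whole vector $x_0$. Hence $v$ can compute $x_{h'}(v)=\min(f(v),(Cx_0)(v))$.

At most $h'$ intervals are handled at once, so the load is $O(h\sigma^6)$. By induction, the link weights used for $[i,j]$ are at most $(j-i)W$. The finite thresholds and the finite entries of $f$ are at most $\Lambda+(j-i)W$. Thus every number fits in a word.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hop}}

\begin{proof}
We may assume that $\gamma<1/2$. We may also assume that $h\le n$, since otherwise each vertex can store its whole row of distances within the claimed bound.

Call a vertex \emph{heavy} if more than $n^{1/2-\gamma/2}$ edges are incident to it. There are $O(n^{1-\gamma/2})$ heavy vertices. For each heavy vertex $z$ and each $0\le j\le h$, the label of $v$ stores $\dist^j(v,z)$ and $\dist^j(z,v)$. This takes $\tilde O(hn^{1-\gamma/2})$ bits.

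Let $G_0$ be obtained by deleting all edges incident to heavy vertices. Apply Lemma~\ref{lem:protocol} to $G_0$ with $\Delta=n^{1/2-\gamma/2}$. The protocol has $R=1+3\lceil\log h\rceil\le4\log(2h)$ rounds. Apply Theorem~\ref{thm:sim} with $\gamma/2$ in place of $\gamma$, and let $c_0\le1$ be the resulting constant. We obtain labels for $\dist^h_{G_0}$ of size
\[
\tilde O\bigl(hn/\sigma+n^{1-\gamma/2}+h\sigma^6n^{1-c_0/R^2}\bigr).
\]
Take $\sigma=\lceil n^{c_0/(7R^2)}\rceil$. The total size is then $\tilde O(h\,n^{1-c/\log^2(2h)})$, where $c=\min(\gamma/2,c_0/112)$.

The decoder returns the smaller of $\dist^h_{G_0}(u,v)$ and
\[
\min\bigl\{\dist^j(u,z)+\dist^{h-j}(z,v):z\text{ heavy},\ 0\le j\le h\bigr\}.
\]
Every finite candidate is the weight of a walk from $u$ to $v$ with at most $h$ edges. An optimal such walk either visits a heavy vertex or lies in $G_0$. Hence the answer is $\dist^h(u,v)$.
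\end{proof}

\begin{corollary}\label{cor:log}
For all constants $\Delta,C\ge1$ there is $\delta>0$ with the following property. Unweighted graphs of maximum degree $\Delta$, directed or undirected, have labels of $O(n^{1-\delta})$ bits that determine $\dist(u,v)$ exactly whenever $\dist(u,v)\le C\log n$.
\end{corollary}

\begin{proof}
Let $r=\lfloor\log n/(4\log(\Delta+1))\rfloor$, which is positive for large $n$. Whenever $\dist(z,z')\le r$, add an edge from $z$ to $z'$ of weight $\dist(z,z')$. The new graph has at most $n(\Delta+1)^r\le n^{5/4}$ edges. Every distance of at most $C\log n$ is attained in it by a walk with at most $h=\lceil C\log n/r\rceil=O(1)$ edges. Apply Theorem~\ref{thm:hop}.
\end{proof}

\section{Approximate Distance Labeling Upper Bound}

We reduce approximate distances to bounded-hop distances by the standard argument with balls and landmarks~\cite{TZ05,AG13}. The earlier schemes use a similar decomposition of a path, and then pay for exploring it at a cost exponential in the number of hops. We apply Theorem~\ref{thm:hop} instead.

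\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\gamma\le1/4$. Let $b=\lceil n^{1/4}\rceil$. For each vertex whose component has at least $b$ vertices, take its $b$ nearest vertices, breaking ties arbitrarily. Let $L$ be a hitting set for these sets, so $|L|=\tilde O(n^{3/4})$. Define
\[
r(z)=\dist(z,L),\qquad B(z)=\{y:\dist(z,y)<r(z)\}.
\]
Then $|B(z)|<b$ for every $z$.

Let $G'$ be the directed graph containing both orientations of each edge of $G$, together with an edge $(z,y)$ of weight $\dist(z,y)$ for every $y\in B(z)$. It has $O(m+nb)=O(n^{3/2-\gamma})$ edges, and its weights are polynomially bounded. Let $h=2\lceil2/\eps\rceil$.

The label of $v$ contains its distances to all vertices of $L$, and its label for $\dist^h_{G'}$ from Theorem~\ref{thm:hop}. Since $h=O(1/\eps)$ and $\log(2h)\le4\log(2/\eps)$, the size is as claimed. The decoder returns
\[
\hat d(u,v)=\min\Bigl(\dist^h_{G'}(u,v),\ \min_{z\in L}\bigl(\dist(u,z)+\dist(z,v)\bigr)\Bigr).
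\]
Every finite candidate is the weight of a walk in $G$, so $\hat d(u,v)\ge\dist(u,v)$.

Suppose that $d=\dist(u,v)$ is finite, and let $P$ be a shortest path from $u$ to $v$. If some $z\in P$ has $r(z)\le\eps d/2$, then the route through the landmark nearest to $z$ has length at most $d+2r(z)\le(1+\eps)d$.

Otherwise, $r(z)>\eps d/2$ for every $z\in P$. We follow $P$ in phases, starting at $u$. Let $z$ be the current vertex, and note that $z\in B(z)$.
\begin{itemize}
\item If $v\in B(z)$, take the edge $(z,v)$ of $G'$ and stop.
\item Otherwise, let $y$ be the last vertex of $P$ that lies in $B(z)$, and let $y'$ be its successor on $P$. Take the edges $(z,y)$ and $(y,y')$.
\end{itemize}
A phase of the second kind advances along $P$ by $\dist(z,y')\ge r(z)>\eps d/2$. Hence there are fewer than $2/\eps$ such phases, and none if $d=0$. The resulting walk in $G'$ has weight $d$ and at most $h$ edges. Thus $\hat d(u,v)=d$.
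\end{proof}

\section{Consequences for 2-Hop Structures}\label{sec:hubs}

The \emph{total size} of a hub labeling is the sum of the sizes of its hub sets. A \emph{$2$-hop shortcut set} of a directed graph is a set of edges from its transitive closure whose addition connects every reachable pair by a path with at most two edges. The \emph{diameter} of a directed graph is its largest finite distance.

\subsection{A Tight Density Tradeoff}

Consider directed graphs with diameter $2k$ and $O(n^{1+\alpha})$ edges, where $k\ge3$ and $0<\alpha<1/k$. For $2$-hop shortcut sets in these graphs, \cite[Section~6]{KKR26} proves an upper bound of $O(n^{2-1/k+\alpha})$ and a lower bound of $n^{2-1/k+\alpha-\alpha/k-o(1)}$. We show that the upper bound has the right exponent. The graph is a variant of the layered graph of~\cite{KKR26}, in which one coordinate has a smaller range and is changed only in the first and last steps.

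\begin{theorem}\label{thm:hub}
Fix an integer $k\ge2$ and $0\le\alpha\le1/k$. For infinitely many $n$, there is an unweighted undirected graph with $n$ vertices and $O(n^{1+\alpha})$ edges on which every hub labeling of stretch strictly smaller than $1+1/k$ has total size at least $n^{2-1/k+\alpha-o(1)}$. This graph has an orientation of diameter $2k$ for which every $2$-hop shortcut set has at least $n^{2-1/k+\alpha-o(1)}$ edges.
\end{theorem}

\begin{proof}
Let $\tau$ be a large integer, let $\mu=\lfloor\tau^{k\alpha}\rfloor$, and let $t=\lfloor\tau/\mu\rfloor$. Put $N_0=\mu$ and $N_1=\dots=N_{k-1}=\tau$. By Behrend's theorem~\cite{Beh46}, there are sets $A_b\subseteq\{0,\dots,N_b-1\}$ with no nontrivial $3$-term arithmetic progression and with $|A_b|\ge N_b\,\tau^{-o(1)}$.

Take layers $0,\dots,2k$, each a copy of $\prod_b\{0,\dots,3N_b-1\}$. Join a vector in layer $\ell$ to every vector in layer $\ell+1$ obtained by adding an element of $A_b$ to coordinate $b=\min(\ell,2k-1-\ell)$. Then replace every vertex of layers $0$ and $2k$ by $t$ copies with the same neighbors.

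The graph has $n=\Theta(\tau^k)$ vertices. The first and last steps contribute $O(\mu\tau^k)$ edges, and each other step contributes $O(\mu\tau^{k-1}\cdot\tau)$ edges. So $m=O(n^{1+\alpha})$.

Choose a copy index $i$, a vector $x$ with $0\le x_b<N_b$, and a vector $s\in\prod_bA_b$. Let $u$ be copy $i$ of $x$ in layer $0$, and let $v$ be copy $i$ of $x+2s$ in layer $2k$. Call $(u,v)$ a \emph{critical pair}. The number of critical pairs is
\[
t\prod_bN_b|A_b|\ge\mu\tau^{2k-1-o(1)}=n^{2-1/k+\alpha-o(1)}.
\]
A path of length $2k$ from $u$ to $v$ increases coordinate $b$ by two elements of $A_b$ whose sum is $2s_b$. Both must equal $s_b$. Hence there is exactly one such path, and by parity every other walk from $u$ to $v$ has length at least $2k+2$.

With stretch below $1+1/k$, the vertices $u$ and $v$ must therefore share a hub $z$ on this path. If $z$ is in a layer $\ell\ge k$, charge the critical pair to $(u,z)$. Otherwise charge it to $(z,v)$. In the first case, the displacement from $u$ to $z$ in coordinate $b$ is $s_b$ or $2s_b$, and $\ell$ and $b$ determine which. So $(u,z)$ determines the critical pair. The second case is symmetric. Thus each hub entry is charged at most twice, which proves the first claim.

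Now orient all edges toward higher layers. After adding a shortcut set, a path with at most two edges from $u$ to $v$ again passes through a vertex $z$ of the unique path. If it is a single edge, take $z=v$. Charge as before. The charged pair spans at least $k\ge2$ layers, so it is a shortcut edge. This proves the second claim.
\end{proof}

\subsection{Discussion}

The following table compares the two kinds of labels for stretch below $1+1/k$ and a constant $k\ge3$.
\[
\begin{array}{l|l|l}
\text{Edges}&\text{Hubs per vertex, lower bound}&\text{Bits per vertex, Theorem~\ref{thm:main}}\\\hline
O(n)&n^{1-1/k-o(1)}&n^{1-\Omega(1/\log^2k)}\\
O(n^{1+1/k})&n^{1-o(1)}&n^{1-\Omega(1/\log^2k)}
\end{array}
\]
General labels are polynomially shorter than hub labelings in the second row for every $k\ge3$, and in the first row for all sufficiently large $k$. Our decoder runs in polynomial time and our encoder in expected polynomial time. The decoder is much slower than a hub lookup, and we have not optimized the constant $c$, which is small.

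Three questions remain open. First, for $k=1$ counting gives a linear lower bound, and Corollary~\ref{cor:k} covers $k\ge3$. The case $k=2$ lies exactly at our limit of $n^{3/2}$ edges. We do not know whether Theorem~\ref{thm:main} extends to all graphs with $n^{2-\gamma}$ edges. Second, the saving in Theorem~\ref{thm:hop} decays as $h$ grows, so it does not give truly sublinear exact labels for all sparse graphs. Third, we know no unconditional lower bound that is polynomially larger than the counting bound $\Omega(\sqrt m)$.

\end{document}
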